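\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Dd}{\mathcal D}
\newcommand{\ex}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title[Almost flat Mumford-Shah minimizers]{Rigidity of almost flat global Mumford-Shah minimizers in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(u,K)$ be a reduced global Mumford-Shah minimizer in $\R^3$ with $K\neq\emptyset$. We prove that if, along one sequence of radii $R\to+\infty$, the set $K\cap B(0,R)$ lies within distance $\eps R$ of some plane, where $\eps$ is a small absolute constant, then $K$ is exactly a plane or a half-plane. This contains a conjecture of Guy David on singular sets contained in a plane. The main tool is an $\eps$-regularity theorem at the crack-front, which requires no assumption on the topology of $K$.
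\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Blowing up a minimizer of the Mumford-Shah functional produces a global minimizer in the sense of Bonnet \cite{b}. This is a pair $(u,K)$ in $\R^N$ which minimizes, in every ball $B$, the energy
$$E(u,K;B):=\int_{B\setminus K}|\nabla u|^2dx+\Hh^{N-1}(K\cap B)$$
among competitors that keep separated the points separated by $K$ (Definition \ref{defms}).

In the plane these objects are now classified. After the work of Bonnet \cite{b}, L\'eger \cite{l}, Bonnet and David \cite{bd} and others, the list was completed in the recent preprints of Deangelis \cite{dea} and OpenAI \cite{oai} on the Mumford-Shah conjecture. The only planar global minimizer with $\nabla u\not\equiv0$ is the cracktip, given in polar coordinates by
$$u_0(\rho,\theta)=\sqrt{2\rho/\pi}\,\cos(\theta/2),\qquad 0<\theta<2\pi.$$

Much less is known in $\R^3$. The known nontrivial examples are the three minimal cones, with $u$ locally constant, and the \emph{crack-front}, which is the product of the cracktip with a line. Regularity near the minimal cones is due to Ambrosio, Fusco and Pallara \cite{afp1} and Lemenant \cite{lreg}. Regularity near the planar cracktip is due to Andersson and Mikayelyan \cite{am} and De Lellis, Focardi and Ghinassi \cite{dfg}. We know of no previous regularity theorem near the crack-front.

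Our starting point is the following problem from \cite[page 571]{d}.

\begin{conj}[David]\label{conj}
If the singular set of a reduced global minimizer in $\R^3$ is a nonempty subset of a plane, then it is a plane or a half-plane.
\end{conj}

The two-dimensional analogue is in \cite{l}. Lemenant excluded the other angular sectors in \cite{lmg}. In \cite{lrig} he proved the conjecture, by a monotonicity formula, when $K$ lies in a half-plane and meets its edge. We prove the whole conjecture, and show that $K$ need not be assumed to lie in a plane. Set
$$\beta(x,r):=\frac1r\inf_P\ \sup_{y\in K\cap B(x,r)}\dist(y,P),$$
where $P$ runs over all affine planes.

\begin{thm}\label{mainth}
There is $\eps_0>0$ with the following property. Let $(u,K)$ be a reduced global minimizer in $\R^3$ such that $K\ne\emptyset$ and
$$\liminf_{R\to+\infty}\beta(0,R)<\eps_0.$$
Then either $K$ is a plane and $u$ is locally constant, or $K$ is a half-plane and $(u,K)$ is the crack-front, up to an isometry and an additive constant.
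\end{thm}

The hypothesis is one-sided, so it allows arbitrary holes, and it says nothing about any bounded part of $K$. It holds for instance if $K$ lies in a slab, or if a single blow-down of $K$ lies in a plane. Theorem \ref{mainth} comes with a local statement, in which the Dirichlet energy is not assumed to be small.

\begin{thm}\label{localth}
There are $\eps_0,c,\sigma>0$ with the following property. Let $(u,K)$ be a reduced minimizer of $E$ in $B(x,r)\subset\R^3$, with $x\in K$ and $\beta(x,r)\le\eps_0$. Then, in suitable orthonormal coordinates, $K$ coincides in $B(x,cr)$ with one of the sets
$$\{x_2=f(x_1,x_3)\}\qquad\text{or}\qquad\{x_2=f(x_1,x_3),\ x_1\ge\gamma(x_3)\},$$
where $f$ and $\gamma$ are of class $C^{1,\sigma}$.
\end{thm}

Let us describe the proof. When $K$ lies exactly in a plane, $u$ solves a sign-changing version of the thin one-phase problem. De Silva and Savin \cite[Theorem 5.5]{ds} classified the nonnegative homogeneous minimizers of that problem in $\R^3$, following an idea of Savin and Valdinoci \cite{sv}. In Section \ref{secplane} we adapt their argument, without sign or homogeneity, and obtain Conjecture \ref{conj}.

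That argument rests on a comparison principle which is lost as soon as $K$ leaves the plane. Most of the paper is therefore devoted to an improvement of flatness at the crack-front. A minimizer close to the crack-front is smooth outside a thin tube around the edge, but nothing is known about its structure inside the tube. We measure the deviation from the model at distance $\rho$ from the edge with the weight $\rho^{5/4}$. If this weighted deviation is at most $\eps$, we show that
\begin{equation}\label{introcacc}
\int|\partial_3u|^2dx+\int_K\nu_3^2\,d\Hh^2\le C\eps^2,
\end{equation}
where $\nu$ is the normal to $K$ and the integrals \emph{include the tube}. The tube has radius about $\eps^{4/5}$, which is much larger than $\eps$. Hence \eqref{introcacc} makes the minimizer almost two-dimensional at the scale of the tube, and planar rigidity shows that the tube is in fact thinner. The decay then comes from the linearized problem, whose boundary conditions on the edge are the conservation of flux, force and torque.

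Several ingredients are borrowed. The test field used for \eqref{introcacc}, and the scheme of excluding concentration along an axis, come from Simon's work on cylindrical tangent cones \cite{simon}. Comparing horizontal slices with the cracktip was used by Lemenant and Mikayelyan \cite{lm}. The polar parametrization, the planar linearized problem and the use of inner variations at the tip appear in \cite{am,dfg}. The expansions at the edge follow Kondrat'ev's method \cite{kon}.

\section{Preliminaries}

Points of $\R^3$ are written $x=(x',z)$, with $x'=x_1+ix_2=\rho e^{i\theta}$ and $z=x_3$. We put $t=\log\rho$, and the subscripts $t,\rho,\theta,z$ on a function denote derivatives. We write $B_r=B(0,r)$ and
$$Q_r=\{\rho<r,\ |z|<r\},\qquad H=\{x_2=0,\ x_1\ge0\},$$
$$u_0+iv_0=\kappa\sqrt\rho\,e^{i\theta/2},\qquad\kappa=\sqrt{2/\pi}.$$
The crack-front is $(u_0,H)$. Integrals in $\theta$ are over $(0,2\pi)$, and integrals over $K$ are with respect to $\Hh^2$.

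A pair $(u,K)$ is admissible in an open set $\Omega\subset\R^N$ if $K$ is relatively closed and $(N-1)$-rectifiable, and $u\in W^{1,2}(B\setminus K)$ for every ball $B\Subset\Omega$. As usual, rectifiability is no restriction \cite{d,dlf}.

\begin{defin}\label{defms}
A competitor for $(u,K)$ in a ball $B\Subset\Omega$ is an admissible pair $(v,L)$, equal to $(u,K)$ outside $B$, such that points of $\Omega\setminus(B\cup K)$ separated by $K$ are also separated by $L$. The pair $(u,K)$ is a minimizer in $\Omega$ if $E(u,K;B)\le E(v,L;B)$ for all such $B$ and $(v,L)$. It is global if $\Omega=\R^N$, and reduced if $K$ is the support of $\Hh^{N-1}|_K$.
\end{defin}

All minimizers below are reduced. The class is invariant under isometries, under addition of constants, and under the rescaling $(r^{-1/2}u(r\,\cdot),r^{-1}K)$. For $N=3$ and $B(x,r)\Subset\Omega$ one has \cite{d}
\begin{equation}\label{ahlfors}
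E(u,K;B(x,r))\le4\pi r^2,\qquad \Hh^2(K\cap B(x,r))\ge r^2/C\ \text{ if }x\in K.
\end{equation}
For compactly supported $f\in W^{1,2}(\Omega\setminus K)$ and $Y\in C^1_c(\Omega;\R^3)$, the first variation gives \cite[Section 7.4]{afp}
\begin{gather}
\int\nabla u\cdot\nabla f=0,\label{outer}\\
\int\big(|\nabla u|^2\div Y-2\nabla u\cdot DY\nabla u\big)+\int_K\div_KY=0.\label{inner}
\end{gather}
We also introduce the axial energy
$$E_3(u,K;\Omega):=\int_{\Omega\setminus K}u_z^2+\int_{K\cap\Omega}\nu_3^2 .$$

Let $\Sigma$ be the closed set of points of $K$ near which $K$ is not a smooth surface without boundary. Two sets are \emph{$\delta$-close in $B$} if every point of either set that lies in $B$ is within distance $\delta$ of the other set. We use the following known results.

\begin{thm}[\cite{afp1}, {\cite[Section 75]{d}}, \cite{lreg}]\label{flat}
There are $\eps_*,c_*,\alpha,C>0$ such that the following holds. Let $(u,K)$ be a minimizer in $B(x,r)\subset\R^3$ with $x\in K$. Assume that $\int_{B(x,r)}|\nabla u|^2\le\eps_*r^2$ and that $K$ is $\eps_*r$-close in $B(x,r)$ to a plane. Then $K$ coincides in $B(x,c_*r)$ with the graph of a function $f$ such that $|\nabla f|\le1$ and $[\nabla f]_{C^{0,\alpha}}\le Cr^{-\alpha}$. Moreover, $\Hh^2(\Sigma)=0$ for every minimizer.
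\end{thm}

On such a graph $u$ satisfies the Neumann condition on both sides, and the mean curvature equals the jump of $|\nabla u|^2$. The graph is smooth, and $u$ is smooth up to it from each side \cite[Chapter 7]{afp}.

\begin{thm}\label{planar}
In $\R^2$ the following holds.
\begin{enumerate}
\item The cracktip is a global minimizer \cite{bd}; see also \cite{ddf}.
\item Let $(u,K)$ be a global minimizer such that all components of $K$ but at most one lie in a fixed compact set. Then $K$ is empty, a line or a union of three half-lines meeting at $120^\circ$, or else $(u,K)$ is the cracktip up to an isometry and an additive constant \cite{bd}; see also \cite[Theorem 1.4.6]{dlf}.
\item If $(u,K)$ is a global minimizer and $K$ lies in a line, then $K$ is empty, a half-line or the line \cite[Proposition 25]{l}.
\end{enumerate}
\end{thm}

\section{Limits of minimizers}

\begin{thm}[{\cite[Sections 37, 38 and 40]{d}}]\label{compact}
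Let $(u_k,K_k)$ be minimizers in open sets that exhaust $\R^3$. A subsequence converges to a reduced global minimizer $(u,K)$ in the following sense: $K_k\to K$ locally in Hausdorff distance, $\nabla u_k\to\nabla u$ in $L^2_{loc}(\R^3)$, and on each component of $\R^3\setminus K$ there are constants $c_k$ such that $u_k-c_k\to u$ locally uniformly.
\end{thm}

\begin{lem}\label{invariant}
\begin{enumerate}
\item If a global minimizer in $\R^3$ is independent of $z$, then its horizontal section is a global minimizer in $\R^2$.
\item If in Theorem \ref{compact} we have $E_3(u_k,K_k;B)\to0$ for every ball $B$, then the limit is independent of $z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Given a competitor for the section in a disc $D$, use it in $D\times(-L,L)$ and add the two discs $\overline D\times\{\pm L\}$ to the singular set. A path that avoids the new set can cross $\{z=\pm L\}$ only outside these discs. Projecting paths to the plane then shows that the topological condition holds. The cost of the discs does not depend on $L$, and we let $L\to+\infty$.

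(2) Along a subsequence, $\Hh^2|_{K_k}$ converges weakly to a measure $\mu$. By \eqref{ahlfors} its support is $K$. Taking $Y=fe_3$ in \eqref{inner} gives
$$\int|\nabla u_k|^2f_z+\int_{K_k}f_z=2\int\partial_zu_k\,\nabla u_k\cdot\nabla f+\int_{K_k}\nu_3\,\nu\cdot\nabla f\longrightarrow0 .$$
Thus $|\nabla u|^2dx+\mu$ is invariant under vertical translations. So is its singular part $\mu$, and hence so is $K$. Finally $u_z=0$ off $K$.
\end{proof}

\section{Singular sets contained in a plane}\label{secplane}

\begin{prop}\label{coplanar}
The conclusion of Theorem \ref{mainth} holds if $K$ is a nonempty subset of a plane.
\end{prop}

\begin{proof}
Let $K\subset P=\{x_2=0\}$. By \eqref{outer}, the even part of $u$ with respect to $P$ is harmonic in $\R^3$. By \eqref{ahlfors} and the mean value property of its gradient, it is constant. If $K=P$, the same reasoning applies to the even extension of each half of $u$, and $u$ is locally constant.

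We now assume that $K\ne P$ and that $u$ is odd. Since $\R^3\setminus K$ is connected, the topological condition is void. In particular $u\not\equiv0$, for otherwise we could erase $K$ in a ball.

Let $v$ be the restriction of $u$ to $\{x_2>0\}$. By \eqref{ahlfors} and Morrey's lemma, $v$ is continuous up to $P$, and it vanishes on $P\setminus K$. Put $G=P\cap\{v\ne0\}$. Near a point of $K\setminus\Sigma$ the even extension of $v$ is harmonic. Its trace on $P$ is analytic there, and is not identically zero, by uniqueness for the Cauchy problem. Therefore $\Hh^2(K\setminus G)=0$. It follows that $K=\overline G$, and that the relative boundary $\partial G$ of $G$ in $P$ is $\Hh^2$-negligible.

Fix $e\in P$ with $|e|\le1$, and let $R$ be large. Let $\eta$ equal $1$ in $B_R$, equal $0$ outside $B_{R^2}$, and equal $2-\log|x|/\log R$ in between. The bi-Lipschitz maps $F^\pm(x)=x\pm\eta(x)e$ preserve $P$ and commute with the reflection in $P$. Let $(u^\pm,K^\pm)$ be the image of $(u,K)$ under $F^\pm$. We compute all energies in $B_{2R^2}$. The terms of first order in $\nabla\eta$ cancel in the sum of the two energies, so \eqref{ahlfors} gives
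$$E(u^+,K^+)+E(u^-,K^-)-2E(u,K)\le C\int|\nabla\eta|^2|\nabla u|^2\le\frac C{\log R}.$$
Since $E(u^-,K^-)\ge E(u,K)$, we get $E(u^+,K^+)\le E(u,K)+C/\log R$.

Let $v^+$ be the upper half of $u^+$, and put $M=\max(v,v^+)$ and $m=\min(v,v^+)$. Extend $M$ and $m$ as odd functions. As singular sets, take the closures $L_M$ and $L_m$ of the subsets of $P$ where their traces do not vanish. On $P\setminus(\partial G\cup F^+(\partial G))$ the signs of $v$ and $v^+$ are locally constant, so taking closures adds no area. At each point $\{M,m\}=\{v,v^+\}$, whence
$$E(M,L_M)+E(m,L_m)=E(u,K)+E(u^+,K^+).$$
Both pairs on the left are competitors. Therefore $E(M,L_M)\le E(u,K)+C/\log R$.

In the upper half of $B_{R-1}$ we have $M=\max(v,v(\cdot-e))$. If this function were not harmonic in some ball of the upper half-space, harmonic replacement would save an amount of energy independent of $R$. This contradicts minimality for large $R$. So $(v(\cdot-e)-v)_+$ is harmonic, and by the strong maximum principle $v(\cdot-e)-v$ does not change sign. Consequently $\partial_ev$ does not change sign, for any $e\in P$.

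Choose a unit vector $e\in P$ such that $\partial_ev$ vanishes at the point $(0,1,0)$. Then $\partial_ev\equiv0$, so $u$ and $K=\overline G$ are invariant in the direction $e$. We conclude by Lemma \ref{invariant}(1) and Theorem \ref{planar}(3) and (2).
\end{proof}

\section{Polar graphs and integration by parts}

\subsection{The excess}
We say that a minimizer is a \emph{polar graph} near $(\rho,z)$ if, in a neighborhood of the corresponding horizontal circle,
$$K=\{\theta=\psi(\rho,z)\},\qquad \tilde u(\rho,\theta,z):=u(\rho e^{i(\theta+\psi)},z)=u_0(\rho,\theta)+W(\rho,\theta,z),$$
where $\psi$ is smooth with $|\psi|<1$, and $W$ is smooth up to $\theta=0$ and $\theta=2\pi$. The pair $U=(\psi,W)$ is then unique. With $\Dd=(\partial_t,\partial_\theta,\rho\partial_z)$ we set
$$|U|(\rho,z)=|\psi|+|\Dd\psi|+\rho^{-1/2}\max_\theta\big(|W|+|\Dd W|\big).$$

\begin{defin}
Let $d(\rho,z)=\min(1,|U|(\rho,z))$ if the minimizer is a polar graph near $(\rho,z)$, and $d(\rho,z)=1$ otherwise. The excess in $Q_r$ is
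$$\ex(r):=\sup_{0<\rho<r,\ |z|<r}(\rho/r)^{5/4}\,d(\rho,z).$$
\end{defin}

These quantities are scale invariant. The inequality $\ex(1)\le\eps$ means that the minimizer is a polar graph with $|U|\le\eps\rho^{-5/4}$ in $Q_1\cap\{\rho>\eps^{4/5}\}$. It gives no information in the remaining tube.

For a polar graph, put
$$A=\tilde u_t-\psi_t\tilde u_\theta,\qquad J=(1+\psi_t^2+\rho^2\psi_z^2)^{1/2}.$$
Then $\rho u_\rho=A$ and $u_z=\tilde u_z-\psi_z\tilde u_\theta$. In the cylindrical frame, $\nu=J^{-1}(e_\theta-\psi_te_\rho-\rho\psi_ze_3)$. The energy becomes
\begin{equation}\label{polarenergy}
\iint\Big\{\int\big[A^2+\tilde u_\theta^2+\rho^2(\tilde u_z-\psi_z\tilde u_\theta)^2\big]d\theta+\rho J\Big\}\,dt\,dz .
\end{equation}
We write $\mathcal B(\rho,z)=(\rho/2,3\rho/2)\times(z-\rho/2,z+\rho/2)$.

\begin{lem}\label{smooth}
\begin{enumerate}
\item There is $\delta_0>0$ such that, if $d\le\delta\le\delta_0$ in $\mathcal B(\rho,z)$, then $|\Dd^m\psi|+\rho^{-1/2}|\Dd^mW|\le C_m\delta$ at $(\rho,z)$, for all $m$.
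\item If minimizers converge to $(u_0,H)$ as in Theorem \ref{compact}, with $c_k=0$, then $d_k\to0$ locally uniformly in $\{\rho>0\}$. Consequently $\ex_k(r)\to0$ for every $r$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By scaling let $\rho=1$. Since $|\nabla u_0|^2$ has no jump across $H$, the mean curvature of $K$ is $O(\delta)$. Interior $W^{2,p}$ estimates show that $\psi$ is $O(\delta)$ in $C^{1,1/2}$. By \eqref{polarenergy}, $W$ solves a linear elliptic equation in divergence form, with a conormal condition at $\theta=0,2\pi$. Its coefficients and data are smooth functions of $(\rho,\theta,\nabla\psi)$, and the data vanish with $\nabla\psi$. By Schauder estimates, on successively smaller boxes, a bound $O(\delta)$ for $\psi$ in $C^{m,1/2}$ gives the same bound for $W$ in $C^{m,1/2}$. The curvature equation then gives it for $\psi$ in $C^{m+1,1/2}$.

(2) Near a point of $H$ off the axis, $\nabla u_0$ is bounded. Hence Theorem \ref{flat} applies to $(u_k,K_k)$ in a fixed small ball when $k$ is large. There the sets $K_k$ are graphs bounded in $C^{1,\alpha}$. By Schauder estimates for the Neumann problem, the $u_k$ are bounded in $C^{1,\alpha}$ on each side. So both converge in $C^1$. Away from $H$ the convergence is smooth. The last assertion follows because $d_k\le1$.
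\end{proof}

\subsection{Fluxes through a cylinder}
Let $\zeta=\zeta(z)$ be a test function, and assume that the minimizer is a polar graph near $\{\tau\}\times\operatorname{supp}\zeta$. In \eqref{outer} and \eqref{inner} we insert cutoffs in $\rho$ that tend to the indicator function of $\{\rho<\tau\}$. If $f$ equals $1$ or $u$ near $\{\rho=\tau\}$, we obtain
\begin{equation}\label{ipp1}
\int_{\rho<\tau}\nabla u\cdot\nabla(\zeta f)=\int\zeta\Big(\int fA\,d\theta\Big)_{\rho=\tau}dz .
\end{equation}
If $X=X(x')$ is a smooth horizontal field and $Y=\zeta X$, we obtain
\begin{equation}\label{ipp2}
\int_{\rho<\tau}\big(|\nabla u|^2\div Y-2\nabla u\cdot DY\nabla u\big)+\int_{K\cap\{\rho<\tau\}}\div_KY=\int\zeta\,\Phi_X(\tau,z)\,dz,
\end{equation}
where
$$\Phi_X=\int\big(|\nabla u|^2X\cdot e_\rho-2u_\rho\,X\cdot\nabla u\big)\rho\,d\theta+X\cdot(Je_\rho+\psi_t\nu)\big|_{\theta=\psi}.$$

We expand these fluxes at fixed $\rho$, writing $\simeq$ for equality up to $O(|U|^2)$. In complex notation,
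\begin{align*}
\Phi_{x'}+i\Phi_{ix'}&\simeq\rho(1+i\psi_t)-\int(A+i\tilde u_\theta)^2d\theta,\\
\Phi_{e_1}+i\Phi_{e_2}&\simeq e^{i\psi}\Big(1+i\psi_t-\frac1\rho\int(A+i\tilde u_\theta)^2e^{i\theta}d\theta\Big).
\end{align*}
Set
$$a=W_t+\tfrac12\psi_tv_0,\qquad b=W_\theta-\tfrac12\psi_tu_0 .$$
Then $A=\frac12u_0+a-\psi_tW_\theta$ and $\tilde u_\theta=-\frac12v_0+W_\theta$. We also have $\int u_0^2\,d\theta=2\rho$, $\int u_0v_0\,d\theta=0$ and $\int v_0W_\theta\,d\theta=-\frac12\int u_0W\,d\theta$. Substitution gives
\begin{equation}\label{charges}
\begin{gathered}
\int A\,d\theta\simeq\int a\,d\theta,\qquad\Phi_{ix'}\simeq\int(av_0-bu_0)\,d\theta,\\
\Phi_{e_1}+i\Phi_{e_2}\simeq-\frac1\rho\int(a+ib)(u_0+iv_0)\,d\theta .
\end{gathered}
\end{equation}
It also gives $\Phi_{x'}\simeq\rho+\int u_0(\frac12W-a)\,d\theta$ and $\int\tilde uA\,d\theta\simeq\rho+\int u_0(\frac12W+a)\,d\theta$. Hence
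\begin{equation}\label{virial}
\Phi_{x'}+\int\tilde uA\,d\theta\simeq2\rho+\int u_0W\,d\theta .
\end{equation}

\section{The linearized problem}

\subsection{Jacobi fields}
We replace $U=(\psi,W)$ by $V=(w,q)$, where
$$q=\tfrac12\kappa\sqrt\rho\,\psi,\qquad w=W+q\sin\tfrac\theta2 .$$
To first order, $w$ is the variation of $u$ at a fixed point of space. In these variables $a=w_t-\frac12q\sin\frac\theta2$ and $b=w_\theta-q_t\cos\frac\theta2$. Put
$$Sw=w|_{\theta=0}+w|_{\theta=2\pi},\qquad\langle V,V'\rangle=\int ww'\,d\theta+\pi qq'.$$
The quadratic part at $U=0$ of the integrand of \eqref{polarenergy} is $\int(a^2+b^2)\,d\theta+\rho^2\langle V_z,V_z\rangle$. Here we used $\frac12\rho\psi_t^2=\int(\frac12\psi_tu_0)^2d\theta$ to complete the square $b^2$. Moreover,
\begin{equation}\label{squares}
\begin{split}
\int(a^2+b^2)\,d\theta={}&\int(w_t^2+w_\theta^2)\,d\theta+\pi\big(q_t^2+\tfrac14q^2\big)+2q_tSw\\
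&-\partial_t\Big(q\int w\sin\tfrac\theta2\,d\theta\Big).
\end{split}
\end{equation}
The linearized Euler-Lagrange system therefore consists of the boundary conditions
\begin{equation}\label{bc}
w_\theta|_{\theta=0}=q_t=-w_\theta|_{\theta=2\pi}
\end{equation}
and of the equation
\begin{equation}\label{jacobi}
\Ll V+\rho^2V_{zz}=0,\qquad\Ll V:=\big(w_{tt}+w_{\theta\theta},\ q_{tt}-\tfrac14q+\tfrac1\pi Sw_t\big).
\end{equation}
In this section all fields are smooth for $\rho>0$ and satisfy \eqref{bc}. Those which solve \eqref{jacobi} are called \emph{Jacobi fields}. By Lemma \ref{smooth}(1), if $\delta_k\to0$ and $d_k/\delta_k$ is locally bounded in $\{\rho>0\}$, then a subsequence of $U_k/\delta_k$ converges locally smoothly to a Jacobi field.

Jacobi fields satisfy the usual interior estimate: $|\Dd^mV|(\rho,z)$ is at most $C_m$ times the quadratic mean of $V$ on $\mathcal B(\rho,z)\times(0,2\pi)$. To see this, rescale to $\rho=1$ and test the weak form given by \eqref{squares} with $\chi^2V$, where $\chi(t,z)$ is a cutoff. The coupling terms are absorbed by means of $|Sw|^2\le\delta\int w_\theta^2\,d\theta+C_\delta\int w^2d\theta$. Repeat this for derivatives in $t$ and $z$, and recover derivatives in $\theta$ from the equation.

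Integration by parts in $\theta$ gives
\begin{gather}
\langle\Ll V,V'\rangle-\langle V,\Ll V'\rangle=\partial_t\,\omega(V,V'),\label{green}\\
\omega(V,V'):=\langle V_t,V'\rangle-\langle V,V'_t\rangle+q'Sw-qSw',\notag
\end{gather}
and, together with \eqref{squares},
\begin{equation}\label{positive}
\langle\Ll V,V\rangle=-\int(a^2+b^2)\,d\theta+\partial_t\Big(\langle V_t,V\rangle+qSw-q\int w\sin\tfrac\theta2\,d\theta\Big).
\end{equation}

Let $\Tt$ be the space spanned by
\begin{align*}
T_1&=\rho^{-1/2}(\cos\tfrac\theta2,0),&T_2&=\rho^{-1/2}(\sin\tfrac\theta2,-1),\\
T_3&=(1,0),&T_4&=\rho^{1/2}(\sin\tfrac\theta2,1).
\end{align*}
Moving the crack-front along a Killing field $Y$ produces the Jacobi field with $w=-Y\cdot\nabla u_0$ and $\rho\psi=Y_2|_H$. For $j=1,2$, the fields $Y=e_j$ and $Y=ze_j-x_je_3$ give $-\frac\kappa2T_j$ and $-\frac\kappa2zT_j$. The field $Y=ix'$ gives $\frac\kappa2T_4$. Adding a constant to $u_0$ gives $T_3$.

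The same fields describe the linearized fluxes. Use the identities $\int w_\theta\cos\frac\theta2\,d\theta=-Sw+\frac12\int w\sin\frac\theta2\,d\theta$ and $\int w_\theta\sin\frac\theta2\,d\theta=-\frac12\int w\cos\frac\theta2\,d\theta$. Then \eqref{charges} becomes
\begin{equation}\label{charges2}
\Phi_{e_j}\simeq-\kappa\,\omega(V,T_j)\ \ (j=1,2),\quad\int A\,d\theta\simeq\omega(V,T_3),\quad\Phi_{ix'}\simeq\kappa\,\omega(V,T_4).
\end{equation}

\subsection{Spectrum of the planar operator}
In this subsection fields do not depend on $z$. We write $V=\Oo(\rho^\gamma)$ if $V$ and each of its derivatives in $(t,\theta)$ are $O(\rho^\gamma)$. Let $\mathcal E$ be the space of solutions of $\Ll V=0$ that are finite sums of terms $t^me^{st}(f(\theta),c)$ with $|\operatorname{Re}s|<3/2$.

\begin{lem}\label{spectrum}
Only the exponents $s=0,\pm\frac12$ occur in $\mathcal E$, and
$$\Tt=\{Z\in\mathcal E:\ \omega(Z,T)=0\text{ for all }T\in\Tt\}.$$
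\end{lem}

\begin{proof}
The problem splits according to the parity of $w$ about $\theta=\pi$. The odd field $e^{st}(s^{-1}\sin s(\theta-\pi),0)$ is a solution when $\cos\pi s=0$. The even field $e^{st}(c_1\cos s(\theta-\pi),c_2)$ is a solution when
$$s(c_1\sin\pi s-c_2)=0,\qquad2c_1s\cos\pi s+\pi(s^2-\tfrac14)c_2=0 .$$
The determinant of this system is $s\sin(\pi s)h(s)$, where
\begin{align*}
h(s)&=\pi(s^2-\tfrac14)+2s\cot\pi s\\
&=-\frac4\pi\big(s^2-\tfrac14\big)^2\sum_{n\ge1}\frac{n^2}{(n^2-\frac14)^2(n^2-s^2)} .
\end{align*}
The second expression follows from the partial fraction expansion of the cotangent and from $h(\frac12)=h'(\frac12)=0$. The series is not real if $s^2$ is not real, and it is positive if $s^2<1$. The first expression shows that $h>0$ on $(1,\frac32)$, and that the determinant is not zero at $s=\pm1$.

In the strip $|\operatorname{Re}s|<3/2$ we thus have simple zeros at $\pm\frac12$ for the odd part, double zeros at $0,\pm\frac12$ for the even part, and no others. The number of independent solutions with a given exponent is the order of the zero, by the local Smith form of a holomorphic matrix. Hence $\dim\mathcal E=8$.

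Let $V^s=e^{st}(\cos s(\theta-\pi),\sin\pi s)$. Then $V^{-1/2}=T_2$, $V^{1/2}=T_4$, and $\Ll V^s=(0,\pi^{-1}e^{st}h(s)\sin\pi s)$. A basis of $\mathcal E$ consists of $T_1,\dots,T_4$ and
\begin{align*}
T_1^*&=\rho^{1/2}(\cos\tfrac\theta2,0),&T_2^*&=\partial_sV^s|_{s=1/2},\\
T_3^*&=(t,8/\pi),&T_4^*&=\partial_sV^s|_{s=-1/2}.
\end{align*}
By \eqref{green}, $\omega$ is independent of $t$ on $\mathcal E$. So it only pairs fields with opposite exponents and the same parity. Also by \eqref{green},
$$\omega(V^s,V^{s'})=e^{(s+s')t}\sin(\pi s)\sin(\pi s')\,\frac{h(s)-h(s')}{s+s'} .$$
Since $h$ has double zeros at $\pm\frac12$, with $h''(\pm\frac12)=-2\pi$, we find that $\omega$ vanishes on $\Tt\times\Tt$. We also find that the matrix $\omega(T_i^*,T_j)$ is diagonal, with entries $\pi$, $\pi$, $2\pi-16/\pi$, $\pi$. None of these is zero.
\end{proof}

For a cutoff $\chi(t)$ we set $V^\chi=(\chi w+2\chi_tq\sin\frac\theta2,\ \chi q)$. This field still satisfies \eqref{bc}.

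\begin{lem}\label{mellin}
\begin{enumerate}
\item If $V=\Oo(\rho^{-1})$ and $\Ll V=\Oo(\rho)$ for $\rho<\rho_1$, then $V=Z+\Oo(\rho^{3/4})$ for a unique $Z\in\mathcal E$. The field $Z$ depends linearly on $V$. Its norm, and each constant in the remainder, are bounded linearly by finitely many of the constants in the hypotheses.
\item If $\Ll V=0$ and $V=\Oo(\rho^{-3/4})$ for all $\rho\in(0,+\infty)$, then $V=0$.
\item If $V$ vanishes for large $\rho$, and $V=Z+\Oo(\rho^{3/4})$ as $\rho\to0$ with $Z\in\Tt$, then $\int_\R\langle\Ll V,V\rangle\,dt\le0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Replacing $V$ by $V^\chi$, we may assume that it vanishes for large $t$. Let $G=\Ll V$. The transform $\hat V(s)=\int e^{-st}V\,dt$ is defined for $\operatorname{Re}s<-1$. The transform $\hat G$ is holomorphic for $\operatorname{Re}s<1$, and decreases rapidly on vertical lines together with its derivatives in $\theta$. We have
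$$\hat w_{\theta\theta}+s^2\hat w=\hat G_1,\quad\hat w_\theta(0)=s\hat q=-\hat w_\theta(2\pi),\quad(s^2-\tfrac14)\hat q+\tfrac s\pi S\hat w=\hat G_2 .$$
By the determinants computed above, the solution of this problem is meromorphic for $-\frac54\le\operatorname{Re}s\le\frac34$, with poles at most at $0,\pm\frac12$. For large $|\operatorname{Im}s|$ it is given by
$$\hat w=g+\hat q\,\frac{\cos s(\theta-\pi)}{\sin\pi s},\qquad h(s)\hat q=\pi\hat G_2-sSg,$$
where $g$ solves the coercive Neumann problem $g_{\theta\theta}+s^2g=\hat G_1$. As $h(s)\sim\pi s^2$, the solution decreases rapidly. We may therefore move the line of integration in the inversion formula from $\operatorname{Re}s=-\frac54$ to $\operatorname{Re}s=\frac34$. The residues belong to $\mathcal E$ because $\hat G$ is holomorphic. The new integral is $\Oo(\rho^{3/4})$, with the stated bounds.

(2) By (1), $V=\Oo(\rho^{-5/8})$ as $\rho\to0$. Hence $\hat V(s)$ is defined for $-\frac34<\operatorname{Re}s<-\frac58$. There it solves the homogeneous problem, so it vanishes.

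(3) Let $T$ be the component of $Z$ along $T_1$ and $T_2$. By \eqref{green} and Lemma \ref{spectrum}, $\int\langle\Ll V,T\rangle\,dt=-\omega(Z,T)=0$. The integral in the statement is thus unchanged if we replace $V$ by $V-T$. This field is a multiple of $T_3$ plus $\Oo(\rho^{1/2})$ at zero, and is $\Oo(\rho^{-1/2})$ at infinity. When we integrate \eqref{positive} for it, both boundary terms vanish.
\end{proof}

\subsection{Regularity along the edge}

\begin{prop}\label{linear}
Let $V$ be a Jacobi field for $0<\rho<1$, $|z|<1$, with $|V|\le\rho^{-3/4}$. Assume that
\begin{equation}\label{edge}
\lim_{\rho\to0}\int\zeta(z)\,\omega(V,T)(\rho,z)\,dz=0\qquad\forall\,T\in\Tt,\ \zeta\in C_c^\infty(-1,1).
\end{equation}
Then there is a linear combination $Z_*$ of $T_1,\dots,T_4,zT_1,zT_2$, with coefficients bounded by an absolute constant $C$, such that for all $r\le1/12$
$$|V-Z_*|+|\Dd(V-Z_*)|\le Cr^{3/2}\rho^{-3/4}\quad\text{in }Q_r .$$
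\end{prop}

\begin{proof}
Mollify $V$ in $z$ at a scale $\lambda<1/8$, and let $Y_j$ be the $j$-th derivative in $z$ of the result. It is a Jacobi field. By the interior estimate, $Y_j=\Oo(\rho^{-3/4})$ for $\rho\le1/4$ and $|z|<3/4$, with constants depending on $\lambda$. Thus $\Ll Y_j=-\rho^2Y_{j+2}=\Oo(\rho^{5/4})$. For each fixed $z$, Lemma \ref{mellin}(1) gives $Y_j=Z+\Oo(\rho^{3/4})$ with $Z\in\mathcal E$. For $T\in\Tt$ we have $\omega(Y_j,T)=\omega(Z,T)+O(\rho^{1/4})$, and this tends to $0$ by \eqref{edge}. Hence $Z\in\Tt$, by Lemma \ref{spectrum}.

Apply Lemma \ref{mellin}(3) to $Y_j^\chi$, where $\chi=1$ for $\rho\le1/8$ and $\chi=0$ for $\rho\ge1/4$. Between these radii the interior estimate bounds all derivatives independently of $\lambda$. So
$$\int_{\rho<1/8}\rho^2\langle Y_{j+2},Y_j\rangle\,dt\ge-C_j,$$
with $C_j$ independent of $\lambda$. The functions $N_j(z)=\int_{\rho<1/8}\rho^2\langle Y_j,Y_j\rangle\,dt$ therefore satisfy
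$$N_0\le C,\qquad2N_{j+1}\le N_j''+2C_j .$$
We integrate against cutoffs in $z$ and argue by induction. This bounds each $N_j$ in $L^1_{loc}(-\frac34,\frac34)$, independently of $\lambda$. Since $|N_j'|\le N_j+N_{j+1}$, each $N_j$ is also bounded pointwise on $[-\frac12,\frac12]$.

Let $\lambda\to0$ and use the interior estimate again. We get $\partial_z^jV=\Oo(\rho^{-1})$, and so $\Ll\partial_z^jV=\Oo(\rho)$, for $\rho<1/12$ and $|z|<1/4$, with absolute constants. By Lemma \ref{mellin}(1) there is a smooth map $z\mapsto Z(z)\in\mathcal E$, with derivatives bounded by absolute constants, such that $\partial_z^j(V-Z(z))=\Oo(\rho^{3/4})$ for all $j$. As before, \eqref{edge} implies that $Z(z)=\sum_i\xi_i(z)T_i\in\Tt$.

Take $Z_*=Z(0)+z\xi_1'(0)T_1+z\xi_2'(0)T_2$. In $Q_r$ the quantity to be estimated is at most $C(z^2\rho^{-1/2}+|z|+\rho^{3/4})\le Cr^{3/2}\rho^{-3/4}$.
\end{proof}

\section{A decay Lemma}

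We first prove \eqref{introcacc}. The point is that the linear term in \eqref{virial} is exactly the one that arises from the minimality of the cracktip.

\begin{lem}\label{cacc}
If $(u,K)$ is a minimizer in $Q_2$ with $\ex(2)\le\eps$, then $E_3(u,K;Q_1)\le C\eps^2$.
\end{lem}

\begin{proof}
Covering by balls and using \eqref{ahlfors}, we have
\begin{equation}\label{tube}
E\big(u,K;\{\rho<\tau,\ |z|<\tfrac32\}\big)\le C\tau\qquad(0<\tau\le1).
\end{equation}
In particular we may assume that $\eps>0$ is small. Let $\rho_0=4\eps^{4/5}$. For $\rho>\rho_0/2$ the pair is a polar graph and $|u|\le2\sqrt\rho$. Let $\bar u$ equal $u$ for $\rho\ge\rho_0$, and equal the truncation of $u$ at the levels $\pm2\sqrt{\rho_0}$ for $\rho<\rho_0$. This creates no new jump, and $\nabla u\cdot\nabla\bar u=|\nabla\bar u|^2$.

Let $\zeta=\eta^2$, where $\eta\in C_c^\infty(-\frac32,\frac32)$ equals $1$ on $[-1,1]$. Put
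$$\Lambda(z)=2+\int u_0(1,\theta)W(1,\theta,z)\,d\theta .$$
Below, volume and surface integrals are taken over $\{\rho<1,\ |z|<\frac32\}$. Add \eqref{ipp1} with $f=\bar u$ to \eqref{ipp2} with $X=x'$, both for $\tau=1$. By \eqref{virial},
\begin{equation}\label{identity}
\begin{split}
\int\zeta\big(|\nabla\bar u|^2+2u_z^2\big)&+\int_K\zeta(1+\nu_3^2)=\int\zeta\Lambda\,dz+O(\eps^2)\\
&+\int\zeta'u_z\,(2x'\cdot\nabla u-\bar u)+\int_K\zeta'\nu_3\,x'\cdot\nu .
\end{split}
\end{equation}

For almost every $z$, the slice of $(\bar u,K)$ at height $z$ is an admissible planar pair. Rotate it so that $\psi(1,z)=0$. Keep it in the closed unit disc $\overline D$. Outside $\overline D$, use the singular set $[1,+\infty)$ and the function $u_0+\phi$, where $\phi=(2-\rho)_+W(1,\theta,z)$. The traces agree on $\partial D$, so this is a competitor for the cracktip. The cracktip has energy $2$ in $D$, and
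$$2\int_{\R^2\setminus D}\nabla u_0\cdot\nabla\phi=2-\Lambda(z),\qquad\int_{\R^2\setminus D}|\nabla\phi|^2\le C\eps^2.$$
By Theorem \ref{planar}(1), the slice has energy at least $\Lambda(z)-C\eps^2$ in $D$. By the coarea inequality,
$$\int\zeta|\nabla\bar u|^2+\int_K\zeta\ \ge\ \int\zeta\Lambda\,dz-C\eps^2 .$$
Subtract this from \eqref{identity}, and use $|\zeta'|\le C|\eta|$ and Young's inequality. We get
$$\int\zeta u_z^2+\int_K\zeta\nu_3^2\le C\eps^2+C\int(2x'\cdot\nabla u-\bar u)^2+C\int_K(x'\cdot\nu)^2 .$$

For $\rho>\rho_0$ we have $|2x'\cdot\nabla u-\bar u|=|2A-\tilde u|\le C\eps\rho^{-3/4}$ and $|x'\cdot\nu|\le\rho|\psi_t|\le C\eps\rho^{-1/4}$. This region contributes at most $C\eps^2\int_0^1\rho^{-1/2}d\rho$. By \eqref{tube} and the bound on $\bar u$, the region $\rho\le\rho_0$ contributes at most $C\rho_0^3\le C\eps^{12/5}$.
\end{proof}

Next we show that the excess cannot concentrate on the axis.

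\begin{lem}\label{noconc}
Let $(u_k,K_k)$ be minimizers in $Q_2$ with $\ex_k(2)\le\eps_k$, where $0<\eps_k\to0$. If $\rho_k\to0$ and $|z_k|\le1/2$, then $\rho_k^{5/4}d_k(\rho_k,z_k)=o(\eps_k)$.
\end{lem}

\begin{proof}
Put $\delta_k=\eps_k\rho_k^{-5/4}$. Translate $(0,0,z_k)$ to the origin and rescale by $\rho_k$, keeping the same notation. In $Q_{1/(2\rho_k)}$ we now have, by Lemma \ref{cacc},
\begin{equation}\label{rescaled}
d_k\le C\delta_k\rho^{-5/4},\qquad E_3(u_k,K_k)\le C\eps_k^2\rho_k^{-2}=C\delta_k^2\rho_k^{1/2}.
\end{equation}
We must show that $d_k(1,0)=o(\delta_k)$. It is enough to do so along a further subsequence of any subsequence, so we assume that $\delta_k\to\delta\in[0,+\infty]$. If $\delta=+\infty$ the claim follows from $d_k\le1$.

If $\delta=0$, then $U_k/\delta_k$ converges to a Jacobi field $V$ defined for all $\rho>0$, with $V=\Oo(\rho^{-3/4})$. The quotients $\partial_zu_k/\delta_k$ and $\nu_3/\delta_k$ converge to $w_z$ and $-\rho\psi_z$. By \eqref{rescaled}, $V$ is independent of $z$. Lemma \ref{mellin}(2) gives $V=0$, which proves the claim.

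If $0<\delta<+\infty$, then $(u_k,K_k)$ converges to a global minimizer. No constant needs to be subtracted far from the axis, because the $u_k$ are locally bounded there. By \eqref{rescaled} and Lemma \ref{invariant}, the limit is the product of a planar global minimizer with $\R$. For large $\rho$, the planar singular set is a single Lipschitz curve $\{\theta=\psi(\rho)\}$, and
$$|\psi|\le C\rho^{-5/4},\qquad|W|\le C\rho^{-3/4}.$$
By Theorem \ref{planar}(2) the planar minimizer is a cracktip. In view of its behavior at infinity, it has the form $u_0(x'-\xi)+c$. The bound on $\psi$ gives $\xi_2=0$. Then $W=c-\frac\kappa2\xi_1\rho^{-1/2}\cos\frac\theta2+O(\rho^{-3/2})$, and the bound on $W$ gives $c=\xi_1=0$. So the limit is exactly $(u_0,H)$, and $d_k(1,0)\to0$ by Lemma \ref{smooth}(2).
\end{proof}

\begin{lem}\label{decay}
There are $\eps_1,C_1>0$ and $\vartheta\in(0,\frac1{100})$ with the following property. Let $(u,K)$ be a minimizer in $Q_4$ with $\ex(4)\le\eps\le\eps_1$. Then there are a rigid motion $g$ and a constant $c$, with $|g(0)|+|Dg-\mathrm{Id}|+|c|\le C_1\eps$, such that the excess of $(u\circ g-c,g^{-1}K)$ in $Q_{8\vartheta}$ is at most $\eps/8$.
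\end{lem}

\begin{proof}
Consider any sequence of minimizers with $\ex_k(4)\le\eps_k$ and $0<\eps_k\to0$. It suffices to prove the conclusion along a subsequence, with $C_1$ and $\vartheta$ independent of the sequence.

We may assume that $U_k/\eps_k$ converges to a Jacobi field $V$, with $|V|\le C\rho^{-3/4}$. Fix $\zeta\in C_c^\infty(-1,1)$ and $\tau\in(0,1)$. For $X\in\{e_1,e_2,ix'\}$ the matrix $DX$ is skew. So \eqref{ipp2}, applied to $(u_k,K_k)$, reads
$$\int\zeta\,\Phi_X(\tau,z)\,dz=-2\int_{\rho<\tau}\zeta'\,\partial_zu_k\,X\cdot\nabla u_k-\int_{K_k\cap\{\rho<\tau\}}\zeta'\nu_3\,X\cdot\nu .$$
Similarly, \eqref{ipp1} with $f=1$ reads $\int\zeta\int A\,d\theta\,dz=\int_{\rho<\tau}\zeta'\partial_zu_k$. By Lemma \ref{cacc}, \eqref{tube} and the Cauchy-Schwarz inequality, these right-hand sides are bounded by $C_\zeta\eps_k\sqrt\tau$. Divide by $\eps_k$ and let $k\to\infty$, using \eqref{charges2}. This gives
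$$\Big|\int\zeta\,\omega(V,T_i)(\tau,z)\,dz\Big|\le C_\zeta\sqrt\tau\qquad(i=1,\dots,4).$$
Thus \eqref{edge} holds, and Proposition \ref{linear} provides a field $Z_*$.

The field $Z_*$ is generated by a Killing field $Y$ and an additive constant $c$, both bounded by an absolute constant. Let $g_k=\exp(\eps_kY)$. We use primes for the quantities attached to $(u_k\circ g_k-\eps_kc,\ g_k^{-1}K_k)$. We claim that
\begin{equation}\label{moved}
\ex_k'(2)\le C\eps_k .
\end{equation}
Let $\rho<2$ and $|z|<2$. If $\eps_k\rho^{-5/4}$ exceeds a small absolute constant, the required bound follows from $d_k'\le1$. Otherwise, center at $(0,0,z)$ and rescale by $\rho$. Over the box $\mathcal B(1,0)$, the original pair is a polar graph of $C^1$ size at most $C\eps_k\rho^{-5/4}$. The rescaled motion is within $C\eps_k/\rho\le C\eps_k\rho^{-5/4}$ of the identity. The implicit function theorem gives $d'_k(\rho,z)\le C\eps_k\rho^{-5/4}$, which proves \eqref{moved}.

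A first order expansion of $g_k$ shows that $U_k'/\eps_k$ converges to the Jacobi field $V-Z_*$. The convergence is locally smooth in $\{\rho>0\}$, by Lemma \ref{smooth}(1). Fix $r<1/12$, and choose points $(\rho_k,z_k)$ that realize $\ex_k'(r)$ up to $o(\eps_k)$. If $\rho_k\to0$, then $\ex'_k(r)=o(\eps_k)$, by \eqref{moved} and Lemma \ref{noconc}. If $\rho_k$ stays away from $0$, we pass to the limit. In all cases
$$\limsup_k\frac{\ex_k'(r)}{\eps_k}\le C\sup_{Q_r}\ \Big(\frac\rho r\Big)^{5/4}\,\frac{|V-Z_*|+|\Dd(V-Z_*)|}{\rho^{1/2}}\le Cr^{1/4},$$
where $C$ is absolute. It remains to choose $r=8\vartheta$ so small that $Cr^{1/4}<1/8$.
\end{proof}

\section{Proof of main results}

Iterating Lemma \ref{decay} gives the $\eps$-regularity theorem at the crack-front.

\begin{prop}\label{front}
There are $\eps_2,C>0$ and $\sigma\in(0,1)$ with the following property. Let $(u,K)$ be a minimizer in $Q_1$ with $\ex(1)\le\eps\le\eps_2$, and put $\delta=\eps^{4/5}$. Then:
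\begin{enumerate}
\item every horizontal section of $Q_1$ meets $\Sigma$;
\item for $p\in\Sigma\cap Q_{1/2}$ there is a half-plane $H_p$, with $p$ on its edge, such that $K$ and $H_p$ are $C\delta s^{1+\sigma}$-close in $B(p,s)$ for all $s\le1/4$;
\item in $Q_{1/100}$, $K$ coincides with $\{x_2=f(x_1,z),\ x_1\ge\gamma(z)\}$ for some $f,\gamma\in C^{1,\sigma}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that a section misses $\Sigma$. By Sard's theorem, some nearby horizontal section of $K\cap\{\rho\le\frac12\}$ is a compact one-dimensional manifold. It has exactly one boundary point, which is impossible.

(2) Let $r_j=\vartheta^j/2$ and $\eta_j=2^{2-j}\eps$. We construct rigid motions $g_j$ with two properties. First, $g_j^{-1}(p)\in\{z=0\}\cap Q_{r_j}$. Second, up to an additive constant, $(u\circ g_j,g_j^{-1}K)$ has excess at most $\eta_j$ in $Q_{r_j}$. Since $p\in\Sigma$, these properties force $|p-g_j(0)|\le\eta_j^{4/5}r_j$.

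For $g_0$ we take a vertical translation. Given $g_j$, Lemma \ref{decay} provides a cylinder of radius $2r_{j+1}$ with excess at most $\eta_j/8$. Its center is within $C\eta_j^{4/5}r_j<r_{j+1}$ of $p$. We slide the center along the new axis to the projection of $p$, and halve the radius. The excess is then at most $2^{5/4}\eta_j/8\le\eta_{j+1}$. This defines $g_{j+1}$, and $|Dg_{j+1}-Dg_j|\le C\eta_j$.

The motions $g_j$ converge to a motion $g$ with $g(0)=p$ and $|Dg-Dg_j|\le C\eta_j$. Put $H_p=g(H)$, and let $\ell_p$ be its edge. In $B(p,r_j/2)$, the sets $K$ and $g_j(H)$ are $C\eta_j^{4/5}r_j$-close, and $\Sigma$ lies within the same distance of the edge of $g_j(H)$. This proves (2), with $\sigma$ defined by $\vartheta^\sigma=2^{-4/5}$. It also shows that
\begin{equation}\label{sigmaline}
\dist(p',\ell_p)\le C\delta|p-p'|^{1+\sigma}\qquad\text{for }p'\in\Sigma\cap B(p,\tfrac14).
\end{equation}

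(3) We work in $Q_{1/50}$. The directions of $H_p$ and $\ell_p$ are within $C\eps$ of those of $H$ and its edge. By (2), they vary by at most $C\delta|p-p'|^\sigma$ between two points $p,p'\in\Sigma$. Together with (1) and \eqref{sigmaline}, this shows that $\Sigma$ is a $C^{1,\sigma}$ graph over the $z$-axis, with small slope. Let $\gamma(z)$ be its first coordinate.

For $x\in\Sigma$ let $P_x$ be the plane containing $H_x$. For $x\in K\setminus\Sigma$ let $P_x$ be the affine tangent plane. In the second case, let $p\in\Sigma$ have the same height as $x$, put $s=|x-p|$, and let $j$ be the largest index with $r_j\ge4s$. The distance from $x$ to the axis of $g_j(Q_{r_j})$ lies between $0.9s$ and $1.1s$, and $r_j\le Cs$. In the coordinates given by $g_j$ we thus have $d\le C\eta_j\le C\delta s^\sigma$ around $x$. By Lemma \ref{smooth}(1), for some absolute $c>0$, the set $K\cap B(x,cs)$ is a graph over $P_p$ with slope at most $C\delta s^\sigma$ and curvature at most $C\delta s^{\sigma-1}$.

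It follows that for all $x,y\in K\cap Q_{1/50}$,
$$\dist(y,P_x)\le C\delta|x-y|^{1+\sigma},\qquad\operatorname{angle}(P_x,P_y)\le C\delta|x-y|^\sigma .$$
Indeed, if $|x-y|<cs$ this is the curvature bound. Otherwise $x$, $y$ and the points of $\Sigma$ at their heights all lie in a ball of radius $C|x-y|$, and we use (2) and the slope bound. If that ball is too large for (2), we compare with $H$ instead.

By Whitney's extension theorem, $K\cap Q_{1/50}$ lies in a graph $\{x_2=f(x_1,z)\}$ with $f$ small in $C^{1,\sigma}$. The curve $\Sigma$ divides this graph into the parts $\{x_1>\gamma(z)\}$ and $\{x_1<\gamma(z)\}$. In each part, $K\setminus\Sigma$ is relatively open and closed. Since $K$ is $C\delta$-close to $H$, it contains the first part and misses the second in $Q_{1/100}$.
\end{proof}

\begin{lem}\label{alternative}
There are $\eps_0,c>0$ with the following property. Let $(u,K)$ be a minimizer in $B(x,r)$, with $x\in K$ and $\beta(x,r)\le\eps_0$. Then for some $s\in[cr,r]$ one of the following holds:
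\begin{enumerate}
\item[(a)] the hypotheses of Theorem \ref{flat} are satisfied in $B(x,s)$;
\item[(b)] there is an isometry $g$ with $x\in g(Q_{s/200})$ and $g(Q_s)\subset B(x,r)$ such that, up to an additive constant, $(u\circ g,g^{-1}K)$ has excess at most $\eps_2$ in $Q_s$.
\end{enumerate}
\end{lem}

\begin{proof}
Otherwise there are counterexamples $(u_k,K_k)$ for $\eps_0=k^{-2}$ and $c=1/k$. Normalize them so that $x=0$ and $r=k$. A subsequence converges to a global minimizer whose singular set contains $0$ and lies in a plane. We apply Proposition \ref{coplanar}.

If the limit is a plane with $\nabla u=0$, then (a) holds with $s=1$ for large $k$. If it is a crack-front with singular set $g(H)$, fix $s\ge1$ such that $0\in g(Q_{s/200})$. Then (b) holds for large $k$, by Lemma \ref{smooth}(2). Both cases give a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{localth}]
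Apply Lemma \ref{alternative}. In case (a) we use Theorem \ref{flat}. In case (b) we use Proposition \ref{front}(3), noting that $B(x,s/200)\subset g(Q_{s/100})$. The theorem follows after decreasing $c$ and $\sigma$ if necessary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainth}]
Fix $x\in K$, and take $x\in\Sigma$ if $\Sigma\ne\emptyset$. The lower limit in the statement does not depend on the center. So Lemma \ref{alternative} applies at $x$ along a sequence of radii tending to infinity, and it provides scales $s_j\to+\infty$.

If $\Sigma=\emptyset$, then (b) is excluded by Proposition \ref{front}(1). Theorem \ref{flat} then gives $\beta(x,R)\le C(R/s_j)^\alpha$ for each fixed $R$ and all large $j$. If $x\in\Sigma$, then (a) is excluded by Theorem \ref{flat}. Proposition \ref{front}(2) then gives $\beta(x,R)\le C(R/s_j)^\sigma$.

In both cases $\beta(x,R)=0$ for every $R$. Hence $K$ lies in a plane, and Proposition \ref{coplanar} completes the proof.
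\end{proof}

\end{document}
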